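# Periodic orbits of planar outer billiards: a proof of the Ivrii-type conjecture for all periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** The outer billiard counterpart of Ivrii's conjecture predicts that the periodic points around a smooth convex table form a null set. It was known for some small periods and special rotation types. We prove it for all periods and all $C^\infty$ convex tables. When corners are allowed, almost every periodic orbit touches the table at corners only. Both facts follow from a statement on Taylor series: a composition of equally oriented outer reflections in curved mirrors is never a rational map.

**Keywords.** Outer billiard, periodic orbit, Galois group, differential field, degeneration.

*AMS Subject Classification: primary 37C83; secondary 12H05, 14H50.*

## 1 Introduction and main results

Ivrii's conjecture, which arose in spectral theory [I], says that the periodic trajectories of a Euclidean billiard have measure zero. The same question has been asked for several related systems, among them the *outer billiard*.

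Let $\Omega\subset\mathbb R^2$ be a compact convex set with non-empty interior, whose boundary is $C^\infty$ outside a finite set. From an exterior point $z$, draw the support line leaving $\Omega$ on its left. If it touches $\Omega$ at a single point $m$, set
$$T(z)=2m-z.\tag{1.1}$$
The map $T$ is defined almost everywhere and preserves area. A *corner* is a boundary point with several support lines. The conjecture is that, in the absence of corners, the periodic points of $T$ form a null set. Two examples show what a proof must take into account.

**Example 1.1.** If $\Omega$ is a parallelogram, the central symmetries in its four corners compose to the identity, and $T$ has an open set of $4$-periodic points.

**Example 1.2.** The maps $T_1,T_2$ of two concentric homothetic ellipses commute (see [Ta]). So curved boundaries can also give an identity, namely $T_1T_2T_1^{-1}T_2^{-1}=\mathrm{id}$, once both orientations are allowed.

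**Definition 1.3.** A *mirror* is a germ of $C^\infty$ curve with non-zero curvature. An *outer reflection* is the germ of the map (1.1) at a point of the tangent line other than the contact point. It is *positive* if the mirror lies on the left of the ray from $z$ to $m$. The mirror is *algebraic* if its Taylor series is algebraic, and *transcendental* otherwise.

### 1.1 Brief overview

Genin and Tabachnikov [GT] proved that the $3$-periodic points of an outer billiard have empty interior. Tumanov and Zharnitsky [TZ] treated period $4$, provided no four corners form a parallelogram. Tumanov [Tu] obtained results for periods $5$ and $6$, and Sharipova [Sh] for the rotation types $(2n+1,n)$ and $(2n,n-1)$. We know of no earlier result covering all periods for arbitrary smooth tables.

For ordinary planar billiards, periods $3$ and $4$ are treated in [R] and [GK], and some classes of algebraic tables in [G, W]. Small periods of outer length billiards are studied in [BT]. For projective billiards the analogous statement is false [Go].

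A similar use of degeneration appears in Fayolle and Raschel [FR]. To decide whether a group generated by two involutions is finite, they let two branch points collide. In the limit the involutions become explicit, and their product is a multiplication or a translation.

An outer billiard also alternates two operations: changing the tangent through a point, and changing the point on a tangent. We let two tangents collide in Sections 3.3 and 3.5, and three in Lemma A.3. For conics we meet exactly the multiplicative and additive forms of [FR].

Degenerate orbits were also used for ordinary billiards in [GK, G]. Passing to Taylor series at a density point is classical, see [SV]. The one deep result we quote is a theorem of Glutsyuk and Shustin [GS], recalled in the appendix.

### 1.2 Periodic points and compositions of reflections

**Theorem 1.4.** *Almost every periodic point of $T$ has an orbit which touches $\Omega$ at corners only. In particular, if $\Omega$ has no corner, the periodic points have Lebesgue measure zero.*

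**Theorem 1.5.** *Let $G$ be the Taylor series of a composition $T_n\circ\dots\circ T_1$ of $n\ge1$ positive outer reflections.*

*(I) If all the mirrors are algebraic, $G$ is not a rational map.*

*(II) If some mirror is transcendental, $G$ is not an algebraic map.*

*Proof of Theorem 1.4 from Theorem 1.5.* Discard the tangent directions at points of zero curvature, and the one-sided tangent directions at the non-smooth points. By Sard's theorem these directions form a null set, so their support lines cover a null set. Near any other exterior point, $T$ is a central symmetry or a positive outer reflection. Almost every orbit consists of such points.

If the theorem fails, then for some $k$ the $k$-periodic points with at least one curved reflection have positive measure. At a density point, $T^k-\mathrm{id}$ has zero Taylor series. Conjugating a positive outer reflection by a central symmetry gives another one. Hence $T^k=S\circ T_n\circ\dots\circ T_1$ near this point, with $S$ affine and $n\ge1$. Then $G=S^{-1}$, contradicting Theorem 1.5. ∎

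### 1.3 Notation

Choose the axes so that none of the $n$ tangent lines is vertical. Let $z_0$ be the variable and let $z_i=(x_i,y_i)$ be the Taylor series of $T_i\circ\dots\circ T_1$. We work in the fraction field of complex formal power series and in its extensions. Each $z_i$ is a system of coordinates, with its two partial derivations.

Write the tangents to the $i$-th mirror as $y=px-q(p)$, where $q''\neq0$, and substitute for $p$ the slope $p_i$ of $z_i-z_{i-1}$. Omitting the index on $p,q,t,m$, we have
$$m=(q',\,pq'-q),\qquad z_{i-1}=m-t(1,p),\qquad z_i=m+t(1,p).\tag{1.2}$$
Positivity means that $tq''>0$ at the base point. We only use that this sign is the same for all $i$, so compositions may be read backwards. In particular $p_{i+1}\ne p_i$, since equality would give the same $q''$ and opposite values of $t$.

Set
$$K_i=\mathbb C(z_i),\qquad J_i=\mathbb C(p,q,q',q'',\dots),\qquad M_i=J_i(t)=J_iK_{i-1}=J_iK_i,$$
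and $N_{a,b}=M_a\cdots M_b$, with $N_{a,a-1}=K_{a-1}$. If $(x,y)$ is $z_{i-1}$ or $z_i$, then
$$dy-p\,dx=(x-q')\,dp.\tag{1.3}$$
Hence $N_{a,b}$ is stable under the derivations of each of $z_{a-1},\dots,z_b$.

## 2 Proof of Part (I) of Theorem 1.5

If $G$ were rational, every function of $z_n$ would be a rational function of $z_0$. We show that, apart from explicit exceptions, this fails even modulo squares. We write $f\sim g$ *in* a field $F$ when $fg$ is a non-zero square in $F$.

### 2.1 Basic properties of algebraic mirrors

The Taylor series of the $i$-th mirror converges and defines an arc of a real irreducible algebraic curve $\gamma_i$, of class $d_i\ge2$. By Lemma A.1, $M_i$ has degree $d_i$ over both $K_{i-1}$ and $K_i$, and its Galois closure has group $S_{d_i}$. Up to squares, the discriminant is a square-free polynomial $\Delta_i$. It is the equation of $\gamma_i$ multiplied, possibly, by linear factors.

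A conic can be written $\{Q=c\}$ in one of two normal forms, using complex affine coordinates in the first case and real ones in the second. The reflection preserves $Q$ and acts as follows:
$$\begin{array}{lll}
Q=xy, & s^2=1-Q/c, & x\mapsto ux,\quad u=\dfrac{1+s}{1-s};\\[2mm]
Q=x^2-y, & s^2=Q-c, & x\mapsto x+2s.
\end{array}\tag{2.1}$$
Here $M_i=K_{i-1}(s)=K_i(s)$ and $\Delta_i=Q-c$. The level sets of $Q$ form the *pencil* of the conic. A *run* is a maximal sequence of consecutive mirrors from one pencil.

By (2.1), the reflections of a run commute. Moreover, two occurrences of a conic in a run use the same root $s$. Indeed, take $Q$ real. Then $z_i-m$ is a fixed constant times $s\,(Q_y,-Q_x)(m)$. The conic bends to the same side of $(Q_y,-Q_x)$ at all its real points, so positivity fixes the sign of $s$. After grouping equal conics, our composition becomes a non-empty word in the following sense.

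**Definition 2.1.** A *letter* is a reflection in a real curve of class at least $3$, or the $k$-th power, $k\ge1$, of a map (2.1) attached to a real conic. A *word* is a sequence of letters such that the conics in each run are distinct, and consecutive letters with the same curve use different tangents.

From now on, indices count letters. Reversing a word, taking a subword or permuting a run gives a word. A *run product at $a$* is a product, possibly empty, of distinct $\Delta_i$ with $i\geq a$ in the run of letter $a$. It equals $1$ if that letter is absent or is not a conic.

**Proposition 2.2.** *Consider a word of $n\ge1$ letters and a square-free polynomial $f$. Assume that $f(z_0)\sim g$ in $N_{1,n}$, where either $g\in K_n$, or $n\ge2$, $d_n=3$ and $g\in M_n$.*

- *If $d_1\ge3$, then $f$ is constant.*
- *If $d_1=2$, each component of $\{f=0\}$ lies in a member of the pencil of $\gamma_1$.*

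Part (I) follows. If $K_n\subset K_0$, every square-free polynomial satisfies the hypothesis for the reversed word, which is absurd.

We prove the proposition by induction, and assume it for words of fewer than $n$ letters. The lemmas below then hold for all words of at most $n$ letters.

### 2.2 Galois groups along a word

Let $\widehat M$ be the Galois closure of $M_1/K_1$.

**Lemma 2.3.** *In (a) and (b), let $1\le j<n$.*

*(a) Suppose $\Delta_{j+1}(z_j)\sim g$ in $N_{1,j}$. If $g\in K_0$, the letters $1,\dots,j+1$ belong to one run. If $j\ge2$, $d_1=3$ and $g\in M_1$, the letters $2,\dots,j+1$ belong to one run.*

*(b) Put $e=d_{j+1}-1$ if $\gamma_j=\gamma_{j+1}$, and $e=d_{j+1}$ otherwise. Then $N_{1,j+1}/N_{1,j}$ has degree $e$, and its Galois closure has group $S_e$. This remains true after adjoining $\widehat M$, unless $j=1$ and $\gamma_1=\gamma_2$.*

*(c) An element of $K_0^*$ which is a square in $N_{1,n}$ is equivalent in $K_0$ to a run product at $1$. If $d_1=3$, an element of $M_1^*$ which is a square in $N_{1,n}$ is equivalent in $M_1$ to $\delta(z_1)$, where either $\delta$ is a run product at $2$, or $\gamma_2=\gamma_1$ and $\delta=\Delta_1$.*

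*Proof.* (a) Apply Proposition 2.2 to the word $j,\dots,1$. It shows that $\gamma_j$ is a conic whose pencil contains $\gamma_{j+1}$. Now $Q(z_j)=Q(z_{j-1})$ and $N_{1,j}=N_{1,j-1}(\sqrt{\Delta_j})$. So $\Delta_{j+1}$ or $\Delta_j\Delta_{j+1}$, evaluated at $z_{j-1}$, is equivalent to $g$ in $N_{1,j-1}$. This polynomial in $Q$ still vanishes simply on $\gamma_{j+1}$. Repeat the argument down to letter $1$, or to letter $2$ in the second case.

(b) Every proper normal subgroup of a symmetric group lies in the alternating group. Hence two extensions with non-trivial symmetric Galois groups are linearly disjoint unless their discriminants are equivalent. This settles $j=1$ when $\gamma_1\ne\gamma_2$. When $\gamma_1=\gamma_2$, we are adjoining a second root of the same equation.

For $j\ge2$, use induction on $j$. The closures of $M_1/K_1$ and $M_{j+1}/K_j$ have the stated symmetric groups over $N_{2,j}$. Suppose their discriminants are equivalent there. By (a), used in both directions, the letters $1,\dots,j+1$ lie in one run. Then $\Delta_1\Delta_{j+1}$ is a square in $K_1(\sqrt{\Delta_2},\dots,\sqrt{\Delta_j})$, which is impossible for distinct conics.

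(c) Take the first $N_{1,j}$ in which the element becomes a square. By (b), the step $N_{1,j}/N_{1,j-1}$ has no proper intermediate field. So it is quadratic, and the element is equivalent to $\Delta_j(z_{j-1})$ in $N_{1,j-1}$. The very first step is quadratic only for a conic or, in the second assertion, for $\gamma_2=\gamma_1$. For later steps, apply (a) and Kummer theory. ∎

Suppose now $d=d_1\ge3$. Number the tangents from $z_1$ to $\gamma_1$ so that letter $1$ uses the first and, if $\gamma_2=\gamma_1$, letter $2$ uses the last. Write $h_1,\dots,h_d$ for the corresponding conjugates of an element $h$. By (b), read backwards, $\mathrm{Gal}(\widehat MN_{2,n}/N_{2,n})=S_e$ permutes the first $e$ indices, where $e=[N_{1,n}:N_{2,n}]$.

**Lemma 2.4.** *Assume $e\ge3$. Let $\delta$ be a run product at $2$, and let $h\in M_1(\sqrt\delta)$. If $h_1\sim h_2$ in $\widehat MN_{2,n}$, then all the $h_\alpha$ are equivalent in $L=\widehat M(\sqrt\delta)$. This applies when $h$ is equivalent in $N_{1,n}$ to an element of $N_{2,n}$.*

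*Proof.* Let $U_j\subset L^*/L^{*2}$ consist of the classes which become squares in $LN_{2,j}$. By Lemma 2.3(b), each step $LN_{2,j}/LN_{2,j-1}$ has no proper intermediate field. So $U_j/U_{j-1}$ has order at most $2$.

These groups are stable under $S_e$, and therefore elements of odd order act trivially on $U_n$. Applying the cycle $(123)$ to $h_1h_2\in U_n$ gives $h_1\sim h_3$ in $L$. Finally, $\mathrm{Gal}(L/K_1(\sqrt\delta))=S_d$ is doubly transitive. ∎

**Lemma 2.5.** *Let $f$ be square-free and non-constant. Assume that the conjugates $f_\alpha$ of $f(z_0)$ are all equivalent in $\widehat M$. Then $f$ does not vanish identically on $\gamma_1$, and $d=4$. Moreover, some $\tau\in\mathrm{Gal}(\widehat M(\sqrt{f_1})/K_1)$ induces the transposition $(23)$ and changes the sign of exactly one of $\sqrt{f_1},\sqrt{f_4}$.*

*Proof.* View $M_1$ as the function field of the surface of pairs (tangent line, point on it). Call an irreducible curve of this surface *horizontal* if the tangent line varies along it and it is not $\{t=0\}$. Both projections $z_0,z_1$ are unramified along horizontal curves.

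Let $A=\{f=0\}$. Mark the horizontal curves which $z_0$ sends into $A$. They are the horizontal curves on which $f(z_0)$ has odd order. Let $A'$ be the union of their images under $z_1$.

Let $C\ne\gamma_1$ be a component of $A'$. We claim that all the horizontal curves above $C$ are marked. If $C$ is a line, there is only one. Otherwise $\widehat M/K_1$ is unramified above $C$, and the hypothesis gives the same parity on all of them.

Suppose that $\gamma_1\subset A$, or that the horizontal curves above $\gamma_1$ are all marked or all unmarked. Then a generic tangent meets $A\cup A'$ in a set symmetric about the contact point. These intersections are simple, except for a possible double one at the contact point. So the equation $P$ of $A\cup A'$ is even on every tangent. Theorem A.2, applied to $P\overline P$, shows that $\gamma_1$ is a conic, a contradiction.

Thus $\gamma_1\not\subset A$, and both parities occur above $\gamma_1$. Let $\tau$ generate an inertia group above $\gamma_1$. It induces a transposition. For a fixed index $\alpha$, it multiplies $\sqrt{f_\alpha}$ by a sign which records the corresponding parity. Both signs occur, so $d\ge4$.

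The kernel of the map from our Galois group to $S_d$ is central, of order at most $2$. If $d\ge5$, any $3$-cycle on fixed indices has a lift of order $3$, and this lift commutes with $\tau$. All the signs would then agree. Hence $d=4$, and a conjugate of $\tau$ induces $(23)$. ∎

### 2.3 The first letter is not a conic

Assume that $f$ is non-constant, and write $\Delta=\Delta_1$.

**Case $e\ge3$.** Lemmas 2.4 and 2.5 apply, so $d=4$. An automorphism inducing the identity of $S_4$ multiplies all the $\sqrt{f_\alpha}$ by one sign.

Suppose $e=4$. Write $f_1=gh_1^2$ and choose $\sqrt{f_\alpha}=h_\alpha\sqrt g$. Every permutation lifts to an automorphism over $N_{2,n}$, which permutes these four roots up to a common sign. So every element of the Galois group does the same, and $\tau$ cannot exist.

Suppose $e=3$. Then $\gamma_2=\gamma_1$ and $f_4=f(z_2)$. The element $\sqrt{f_1}\sqrt{f_4}\sqrt{\Delta(z_1)}$ is fixed by $\tau$ and by the central kernel, so it lies in $M_1M_2$. Consequently
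$$\Delta(z_1)\sim g\,f(z_2)$$
in $N_{1,n}$. This also holds in $N_{2,n}$, because $e$ is odd. The right side lies in $N_{3,n}$. Lemmas 2.4 and 2.5 therefore apply to the polynomial $\Delta$ and the word $2,\dots,n$. This is impossible, since $\Delta$ vanishes on $\gamma_2$.

**Case $e=2$.** Here $d=3$, $\gamma_2=\gamma_1$ and $f_3=f(z_2)$. Let $\nu=f_1f_2f_3\in K_1$. Taking norms shows that $f_1f_2=\nu/f(z_2)\in M_2$ is a square in $N_{2,n}$. By Lemma 2.3(c),
$$\nu\sim(f\delta)(z_2)\quad\text{in }M_2,$$
where $\delta$ is $\Delta$ or a run product at $3$. Apply Proposition 2.2 to the single letter $2$, in both directions. We find that $\nu$ is a square in $K_1$ and that $f=\delta$ up to a constant. Lemma A.3 excludes $\delta=\Delta$. So $\delta$ is a non-empty run product, and $f_1f_2\sim\delta(z_2)$ in $M_2$.

We use the identities
$$h=f_1+f_2+2\sqrt{f_1f_2},\qquad f_1h=\bigl(f_1+\sqrt{f_1f_2}\bigr)^2,\qquad hh^*=(f_1-f_2)^2,\tag{2.2}$$
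where $*$ changes the sign of the root. Here $f_1\ne f_2$, as $\delta(z_2)$ is not a square in $M_2$. Thus $h\in M_2(\sqrt\delta)$ and $hh^*\sim\Delta(z_1)$ in $M_2$. After multiplying $h$ by $\Delta(z_1)$ if necessary, we have $h\sim g$ in $N_{2,n}$, with $g\in N_{3,n}$.

Let $\widehat M_2$ be the Galois closure of $M_2/K_2$. By Lemma 2.4 for the word $2,\dots,n$, the three conjugates of $h$ are equivalent in $\widehat M_2(\sqrt\delta)$. The same follows for $h^*$, and hence for $\Delta(z_1)$. By Lemma 2.4 again, the conjugates of $\Delta(z_1)$ are equivalent in $\widehat M_2$. This contradicts Lemma 2.5.

### 2.4 The first letter is a conic

Normalize $\gamma_1$ as $xy=1$ or $y=x^2$, and let $k$ be its exponent. With $x=x_1$, we have $M_1=\mathbb C(x,s)$. Let $\sigma_0,\sigma_1$ be the involutions of $M_1$ over $K_0,K_1$. By (2.1), their product is, up to inversion,
$$\rho(x,s)=(u^{2k}x,\,s)\qquad\text{or}\qquad\rho(x,s)=(x+4ks,\,s).\tag{2.3}$$

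Consider the irreducible curves of the $(x,s)$-plane on which $s$ varies, excluding $x=0$ in the first case. For both $z_0$ and $z_1$, they lie unramified above the plane curves not contained in a member of the pencil. No power $\rho^j$, $j\ne0$, preserves such a curve. Let $\mathcal D$ be the finite set of those on which $f(z_0)$ has odd order. We must show that $\mathcal D$ is empty. Suppose it is not.

The norm of $f(z_0)$ to $K_1$ is a square in $N_{2,n}$. So it is equivalent to a run product $\delta$ at $2$. Thus the symmetric difference $\mathcal D+\sigma_1\mathcal D$ consists of our curves above $\{\delta(z_1)=0\}$. None of them is fixed by $\sigma_1$, so each maps birationally onto a conic.

Since $\sigma_0\mathcal D=\mathcal D$, we have $\sigma_1\mathcal D=\rho^{\pm1}\mathcal D$. The two ends of $\mathcal D$ in a $\rho$-orbit therefore give curves $a$ and $\rho^ja$ in $\mathcal D+\sigma_1\mathcal D$, with $j\ge1$.

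On each of these two curves, the abscissae of the two contact points seen from $z_1$ are functions of degree $1$. Indeed, they are non-constant, and their degrees add up to $2$, the number of intersections of a tangent with a conic.

**The multiplicative case.** The abscissae are $w=x/(1+s)$ and $uw$. So $w$ and $u^{2kj+1}w$ both have degree $1$ on $a$. Their quotient has degree at most $2$, whereas $u$ is non-constant and $2kj+1\ge3$. This is a contradiction.

**The additive case.** The four functions $x\pm s$ and $x+4kjs\pm s$ have degree $1$ on $a$. At a pole of $s$, at least three of them have a pole. Functions of degree $1$ with a common pole are affinely related. So $x=x_*+cs$ on $a$, for constants $x_*,c$, and the conic under $a$ is
$$y=x^2-(x-x_*)^2/c^2.$$
The conic under $\rho^ja$ is obtained by replacing $c$ with $c+4kj$. Both lie in one pencil, so $c=-2kj$. The parabolas of that pencil thus have leading coefficient
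$$b=1-c^{-2}\in(0,1).$$

The function $x^2-y$ is a square on every conic of $\delta$. Only one member of the pencil has this property, the one tangent to $\gamma_1$. Permuting the run, we may assume $\delta=\Delta_2$.

Apply (2.2) to $f(z_0)$ and its conjugate. This gives $h\in M_2$ whose norm to $K_1$ is equivalent to $\Delta_1(z_1)$. After multiplying by $\Delta_1(z_1)$ if necessary, $h\sim g$ in $N_{2,n}$. Since $g\in N_{3,n}$, the norm of $h$ to $K_2$ is equivalent to a run product at $3$. In particular, it has odd order only on real curves.

Choose real coordinates in which $\gamma_2$ is $y=x^2$ and $\gamma_1$ is $y=x^2/b$. Let $s$ and $k$ now refer to letter $2$, and put $a_c=\{x_1=cs\}$. The involutions of $M_2$ over $K_1$ and $K_2$ send $a_c$ to $a_{-c}$ and $a_{-c-4k}$ respectively.

The curves above $\gamma_1$ are $a_{\pm c_0}$, where $c_0^2=b/(b-1)<0$. The function $h$ has odd order on one of them, say $a_{c_0}$. Suppose it has odd order on $a_c$, with $c=c_0+4kj$ and $j\ge0$. The image of $a_c$ under $z_2$ is the non-real parabola
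$$y=\bigl(1-(c+2k)^{-2}\bigr)x^2.$$
So $h$ has odd order on $a_{-c-4k}$. This curve is not above $\gamma_1$, so $h$ also has odd order on $a_{c+4k}$. We obtain infinitely many such curves, a contradiction.

This proves Proposition 2.2 and Part (I). ∎

## 3 Proof of Part (II) of Theorem 1.5

Indices again count reflections. We argue by induction and assume Theorem 1.5 for fewer than $n$ reflections.

**Proposition 3.1.** *If the $j$-th mirror is transcendental, then $p_j$ is transcendental over $N_{1,j-1}$ and over $N_{j+1,n}$.*

Part (II) follows. Let $j$ be the last transcendental mirror, so that $z_j$ is algebraic over $K_n$. If $G$ were algebraic, then $z_j$, and with it $p_j$, would be algebraic over $N_{1,j-1}$.

### 3.1 Basic properties of first integrals

We use a standard consequence of the Wronskian criterion [K].

> (W) A subfield stable under a derivation is linearly disjoint from the kernel of that derivation, over their intersection.

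If $z=(x,y)$ is either end of a reflection, the derivation $X=\partial_x+p\partial_y$ kills the field $J$ of the mirror. Let $J^*$ be the field of another mirror, with slope $p^*$. Applying (W) to $X/Xp^*$ gives
$$dp\wedge dp^*\ne0\ \Longrightarrow\ J\text{ and }J^*\text{ are linearly disjoint over }\mathbb C.\tag{3.1}$$

**Lemma 3.2.** *Let $F\supset\mathbb C(z)$ be a differential field with field of constants $\mathbf k$, and assume that $p$ is transcendental over $F$.*

*(a) An element killed by $X$ and algebraic over $FJ$ is algebraic over $\mathbf kJ$.*

*(b) If $\mathbf k=\mathbb C$, then $F$ and $J(z)$ are linearly disjoint over $\mathbb C(z)$.*

*Proof.* Both assertions follow from (W) once we know that the kernel $I$ of $X$ in $F(p)$ is $\mathbf k(p,q)$, where $q=px-y$.

For this computation, extend $\partial_x,\partial_y$ from $F$ by making them kill $p$. This does not change $X$. The derivations $D_\lambda=\partial_p+(x-\lambda)\partial_y$, $\lambda\in\mathbb C$, commute with one another and with $X$.

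Let $f\in I$. For large $d$, the elements $p^a,p^af$, $0\le a\le d$, are linearly dependent over $F$. Their Wronskian for $D_\lambda$ is a polynomial in $\lambda$ over $I$, and it vanishes at $\lambda=x$. Since $Xx=1$, the element $x$ is transcendental over $I$. So the Wronskian vanishes for all $\lambda$, and $f\in I_\lambda(p)$, where $I_\lambda=I\cap\ker D_\lambda$.

We have $q\in I_0$ and $q-p\in I_1$. By (W), $I_0$ and $I_1$ are linearly disjoint over $\mathbf k$. Hence $f\in I_0(q-p)\cap I_1(q)=\mathbf k(p,q)$. ∎

### 3.2 A shortest dependence

For a transcendental mirror, $J_j$ has transcendence degree at least $2$, and $M_j$ at least $3$. So $p_j$ is transcendental over $K_{j-1}$ and over $K_j$.

Suppose Proposition 3.1 fails. Choose a shortest interval $[i,j]$ on which it fails, in either direction. We may assume that mirror $j$ is transcendental and that $p_j$ is algebraic over $N_{i,j-1}$. Put
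$$N=N_{i+1,j-1},\qquad z=z_i,\qquad \tilde z=z_{j-1}.$$
Write $p,q,t,J,M,X$ for mirror $i$, and add tildes for mirror $j$.

By minimality, $\tilde p$ is transcendental over $N$. So $p$ is too, and mirror $i$ is transcendental. Also, $p$ is algebraic over $N\tilde M$. Otherwise Lemma 3.2(b) would make $NM$ and $N\tilde M$ linearly disjoint over $N$.

Thus $NM$ and $N\tilde M$ have the same algebraic closure $F$. Let $r$ be its transcendence degree over $N$. By Lemma 3.2(b), both $J$ and $\tilde J$ have transcendence degree $r+1$ over $\mathbb C$. We make three observations.

- *We have $dp\wedge d\tilde p\ne0$.* Otherwise $X$ kills $\tilde p$ and $\tilde q$, so $X\tilde z$ and $X^2\tilde z$ are parallel to $(1,\tilde p)$. For $j=i+1$ this gives $p=\tilde p$, which is excluded. For $j>i+1$, the expression $X\tilde z\wedge X^2\tilde z$ is a polynomial in $p$ over $N$, so it vanishes identically. Then $z\mapsto\tilde z$ sends lines to lines and is projective. This contradicts the induction hypothesis.

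- *The number $r$ is finite.* Otherwise $p,q',q'',\dots$ are algebraically independent over $N$. Let $a\geq0$ be minimal such that $\tilde p$ lies in the algebraic closure $F_a$ of $N(p,q',\dots,q^{(a)})$. Apply $\tilde X$ to this algebraic dependence, using $\tilde X\tilde p=0$. If $a\ge1$, we get $q^{(a+1)}\tilde Xp\in F_a$. If $a=0$, we get $\tilde Xp\in F_0$. Both contradict
$$\tilde Xp=\frac{\tilde Xy-p\tilde Xx}{x-q'}\ne0.$$

- *Some mirror between $i$ and $j$ is transcendental.* Otherwise $N$ is algebraic over $\mathbb C(z)$, and $F$ has transcendence degree $1$ over $J$. This contradicts (3.1).

Let $l$ be the first transcendental mirror after $i$. Then $K_i$ and $K_{l-1}$ have the same algebraic closure, which we call $\mathbb K$.

### 3.3 The limit when two tangents to the last mirror collide

The coordinates of the contact point $\tilde m$ are algebraically independent. Identify $\tilde z\in N^2$ with $\tilde m\in\tilde J^2$, and take a composite of $N$ and $\tilde J$ in which they are algebraically independent over $\mathbb C(\tilde m)$. Let $R$ be its algebraic closure. It carries a derivation $D$, equal to $d/d\tilde p$ on $\tilde J$ and to $\tilde q''(\partial_{\tilde x}+\tilde p\partial_{\tilde y})$ on $N$.

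We expand in Puiseux series in $\tau$ over $R$. Elements of $\tilde J$ become constant series, $\tilde t$ becomes $\tau$, and $f\in N$ becomes its Taylor series
$$\sum_{a\ge0}\frac{(-\tau)^a}{a!}(\partial_{\tilde x}+\tilde p\partial_{\tilde y})^af,\tag{3.2}$$
in which $\tilde p$ is treated as a constant. These rules agree on $\mathbb C(\tilde z)$.

A transcendence basis of $N/\mathbb C(\tilde z)$ has residues algebraically independent over $\tilde J$. So the image of $N$ is algebraically independent from $\tilde J((\tau))$ over $\mathbb C(\tilde z)$. Together with Lemma 3.2(b), this shows that the rules embed $N\tilde M$. We extend the embedding to $F$.

Let $v$ be the $\tau$-adic valuation, which is trivial on $N$. By the chain rule,
$$\partial_{\tilde y}=-\tau^{-1}(D+\tilde q''\partial_\tau),\qquad \partial_{\tilde x}+\tilde p\partial_{\tilde y}=-\partial_\tau.\tag{3.3}$$
In particular, $\partial_{\tilde y}$ lowers every non-zero valuation by exactly $2$.

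The next lemma says that mirror $i$ degenerates at the same time.

**Lemma 3.3.** *Either $v$ is non-trivial on $J$, or $v(t)>0$.*

*Proof.* We construct the exchange $\sigma$ of the two colliding tangents. For $c\in R$, put $\sigma c=\sum_a\varepsilon^aD^ac/a!$, where
$$\varepsilon=-2\tau/\tilde q''+\dots\in\tilde J[[\tau]]$$
is the non-zero solution of $\sigma\tilde q-\tilde q=\varepsilon\tilde x$. Put $\sigma\tau=\sigma\tilde q'-\tilde x=-\tau+\cdots$, and extend $\sigma$ to Puiseux series. It preserves $v$, acts trivially on residues, and fixes $\tilde z$. By the chain rule it commutes with $\partial_{\tilde x}$ and $\partial_{\tilde y}$.

If all derivatives of $f$ have valuation $\ge0$, then all derivatives of $\sigma f-f$ have positive valuation. By (3.3), this forces $\sigma f=f$.

Suppose the lemma is false. The ring $N[J,1/t]$ is stable under differentiation by (1.3), and its elements have valuation $\geq0$. So $\sigma$ fixes $NM$ and preserves $F$. Hence $\sigma\tilde J$ is algebraic over $N\tilde M$. It lies in $\tilde J((\tau))$, so it is algebraic over $\tilde M=\tilde J(\tau)$.

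However, $\partial_\tau(\sigma\tilde p)\ne0$. By the argument for (3.1), $\sigma\tilde J$ is linearly disjoint from $\tilde J$ over $\mathbb C$. Its transcendence degree is at least $2$, a contradiction. ∎

**Lemma 3.4.** *The residue field $\overline M\subset R$ of $M$ is algebraically independent from $N$ over $\mathbb C(z)$.*

*Proof.* The field $R$ has transcendence degree $r-1$ over $N$. Since $v$ is non-trivial on $M$, the field $\overline M$ has transcendence degree at most $r-1$ over $\mathbb C(z)$. It thus suffices to show that $R$ is algebraic over $N\overline M$.

By (3.3), one of $\partial_x,\partial_y$, say $\partial$, satisfies
$$\partial(c\tau^b)=\kappa bc\,\tau^{b-2}+O(\tau^{b-1})$$
for a fixed $\kappa\in R^*$. As $r$ is finite, $M$ is finitely generated. Its completion $M^c$ lies in some $R((\tau^{1/e}))$ and is stable under $\partial$.

Choose $\pi\in M^*$ with $v(\pi)>0$. If $v(g)\ge0$, then $\partial(g\pi/\partial\pi)$ has the leading term of $g$, up to a non-zero rational factor. Successive approximations therefore give $h\in M^c$ with $v(h)=2$ and $\partial h=1$.

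The operator $h\partial$ multiplies a leading term of valuation $b$ by $b/2$. By successive approximations again, each element of $M^c$ is a convergent sum of eigenvectors of $h\partial$ lying in $M^c$. Such an eigenvector is $ch^{b/2}$ with $\partial c=0$. A power of $c$ lies in $M^c$, so the residue of $c$ is algebraic over $\overline M$.

An element $f\in N$ has a similar expansion $\sum_a c_ah^a/a!$, with
$$c_a=\sum_b\frac{(-h)^b}{b!}\,\partial^{a+b}f.$$
Here $\partial c_a=0$, and the residue of $c_a$ lies in $N$.

The residue map is injective on $\ker\partial$. Hence all elements of $NM$ are Puiseux series in $h$ whose coefficients have residues algebraic over $N\overline M$. This concludes the proof, because $R$ is algebraic over the residue field of $NM$. ∎

### 3.4 Variation of an intermediate mirror

By minimality and Lemma 3.2(b), $M_l$ and $N_{l+1,j}$ are linearly disjoint over $K_l$. The field $F$ is algebraic over their composite.

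Let $\nabla$ be the universal derivation of $M_l$ over $K_l$, with values in the space of Kähler differentials. The derivations of $z_l$ act on that space and commute with $\nabla$. Regard a basis of it as a family of indeterminates, and adjoin them to $N,F,R$ to get fields $N^+,F^+,R^+$.

Then $N^+\subset F^+$ are differential fields. Moreover, $\nabla$ extends to a derivation $F\to F^+$ which kills $N_{l+1,j}$, sends $N$ into $N^+$, and commutes with $\partial_{\tilde x},\partial_{\tilde y}$. Let $\mathbf k$ be the field of constants of $N^+$.

Formula (3.2) extends our expansions to $F^+$, with coefficients in $R^+$. There is a derivation $R\to R^+$ equal to $\nabla$ on $N$ and to $0$ on $\tilde J$. Acting on coefficients, it agrees with $\nabla$ on $N\tilde M$, hence on $F$. Therefore
$$v(\nabla f)\ge v(f)\qquad(f\in F).\tag{3.4}$$

For $f,g\in J$ with $dg\ne0$, put
$$\varphi_{f,g}=\nabla f-\lambda\nabla g,\qquad\lambda=df/dg\in J.\tag{3.5}$$
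Applying $\nabla$ to $df=\lambda\,dg$ gives $d\varphi_{f,g}=\nabla\lambda\,dg-\nabla g\,d\lambda$, a multiple of $dp$. So $X\varphi_{f,g}=0$. By Lemma 3.2(a), applied to $N^+$, the element $\varphi_{f,g}$ is algebraic over $\mathbf kJ$.

**Lemma 3.5.** *There are $A,B\in\mathbb K$, not both zero, such that $A\nabla y_{l-1}-B\nabla x_{l-1}$ is algebraic over $\mathbf k(z_{l-1})$.*

*Proof.* The Jacobian matrix of $z\mapsto z_{l-1}$ has entries in $\mathbb K$, so we may prove the assertion with $z$ in place of $z_{l-1}$. Exchanging $x$ and $y$ if necessary, assume $v(p)\ge0$. Then $v(q)\ge0$, and
$$\nabla y-p\nabla x=x\nabla p-\nabla q=t\nabla p-\varphi_{q,p}.$$
Let $w=\nabla y-\bar p\nabla x$ be the residue of this element, where $\bar p\in\overline M$ is the residue of $p$.

If $v(t)>0$, then by (3.4) $w$ is the residue of $-\varphi_{q,p}$. Otherwise Lemma 3.3 provides $\pi\in J^*$ with $v(\pi)>0$. Since $dp/d\pi=\partial_\tau p/\partial_\tau\pi$, we have $v(\pi\,dp/d\pi)>0$, and likewise for $q$. By (3.4), $w$ is then the residue of $x\varphi_{p,\pi}-\varphi_{q,\pi}$.

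In both cases, $w$ is algebraic over the residue field of $\mathbf kM$. By Lemma 3.4, $N^+$ and $\overline M$ are algebraically independent over $\mathbb C(z)$. In particular, that residue field is algebraic over $\mathbf k\overline M$.

By the same independence, every derivation of $N^+$ over $\mathbf k(z)$ extends so as to kill $\overline M$. It then kills $w$ and $\bar p$. If $\bar p\in\mathbb K$, this shows that $w$ is algebraic over $\mathbf k(z)$. If not, $\bar p$ is transcendental over $N^+$. Each such derivation then kills both $\nabla x$ and $\nabla y$, so both are algebraic over $\mathbf k(z)$. ∎

### 3.5 The limit at the intermediate mirror

From now on $p,q,t,m,J,X$ refer to mirror $l$, and $z=(x,y)=z_{l-1}$. Put
$$\varphi=\nabla q-q'\nabla p,\qquad\psi=\nabla q'-q''\nabla p.$$
As for (3.5), both are killed by $X$. Since $\nabla z_l=0$, formula (1.2) gives
$$\varphi=t\nabla p\ne0,\qquad\nabla x=2(\psi+q''\varphi/t),\qquad\nabla y-p\nabla x=-2\varphi.$$
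Lemma 3.5 therefore says that
$$g=A\varphi+(B-pA)(\psi+q''\varphi/t)\tag{3.6}$$
is algebraic over $\mathbf k(z)$.

Let $I$ be the kernel of $X$ in an algebraic closure of $N^+$. It contains $\mathbf k$, $J$, $\varphi$ and $\psi$, and $X=-\partial_t$ on $I(t)$. Expand at $t=0$, where $z$ becomes $m$. By (W), the coordinates of $m$ are algebraically independent over $\mathbf k$. So every non-zero element algebraic over $\mathbf k(z)$ has a finite non-zero limit.

In particular, $g$ has no pole, which forces $B(m)=pA(m)$. Hence $A\neq0$, and we may normalize $A=1$, $B=P$. Differentiating $P(m)=p$ along the mirror gives $q''(P_x+pP_y)(m)=1$. Thus
$$P(z)-p=-t/q''+O(t^2).$$
By (3.6), $g$ tends to $0$. Therefore $g=0$.

It follows that $P$ is a Möbius function of $t$ over $I$, so $2\,XP\cdot X^3P=3(X^2P)^2$. This is a polynomial relation in $p$ over $\mathbb K$, and $p$ is transcendental over $\mathbb K$. So it holds for every slope: the algebraic function $P$ is Möbius or constant on each generic line. It is thus rational, and is a quotient of two affine functions. Rescaling, we may take $A$ and $B$ affine in (3.6), still with $g=0$.

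Put $\lambda=B_x-pA_x+p(B_y-pA_y)$. The coefficient of $t$ in $g=0$ gives
$$(A_x+pA_y)\varphi+\lambda\psi=0.$$
Next, apply the derivation $\nabla-(\nabla p)\,d/dp$ to $B(m)=pA(m)$. It kills $p$ and sends $m$ to $(\psi,\,p\psi-\varphi)$, so
$$\lambda\psi=(B_y-pA_y)\varphi.$$
Together these relations yield $A_x+B_y=0$. Hence $(A,B)=(Q_y,-Q_x)$ for a non-constant polynomial $Q$ of degree at most $2$. The equality $B(m)=pA(m)$ now says that $Q(m)$ is constant. So mirror $l$ is algebraic, a contradiction.

This proves Proposition 3.1 and completes the proof of Theorem 1.5. ∎

## 4 Miscellaneous remarks

- At a $k$-periodic point whose contact points all have positive curvature, $T^k-\mathrm{id}$ vanishes only to finite order. This is the outer billiard form of the absence of absolutely periodic orbits, conjectured for ordinary billiards in [SV].
- A periodic orbit using only corners needs at least three of them. So the periodic points form a null set as soon as $\Omega$ has at most two corners.
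- For period $4$, Theorem 1.4 gives the parallelogram condition of [TZ].
- Positivity is used twice: to exclude $p_{i+1}=p_i$, and to prevent cancellation inside a run of conics. The relation $TT^{-1}=\mathrm{id}$ and Example 1.2 show that both uses are necessary.
- The proof uses the whole Taylor series. It does not cover tables of finite smoothness, or outer billiards in higher dimensions.

## Appendix A. About the tangents to an algebraic curve

Let $\gamma$ be an irreducible plane curve of class $d\ge2$. The pairs (tangent line, finite point on it) form a smooth surface, once the dual curve is normalized.

**Lemma A.1.** *The projection of this surface to $\mathbb C^2$ is finite of degree $d$, with monodromy group $S_d$. It is simply ramified along the curve of contact points. Any other ramification curve is a tangent line corresponding to a singular point of the dual curve.*

The monodromy statement is the uniform position theorem for the dual curve [ACGH, Chapter III]. The rest follows from (1.3), written in a local parameter of the dual curve.

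**Theorem A.2** (Glutsyuk and Shustin [GS]). *Let $C\subset\mathbb R^2$ be a real-analytic arc with non-zero curvature. Suppose that a non-constant real polynomial takes equal values at any two points of a tangent to $C$ which are symmetric about the contact point. Then $C$ lies on a conic.*

**Lemma A.3.** *For a reflection $z_0\mapsto z_1$ in a curve $\gamma$ of class $3$, the norm of $\Delta(z_0)$ to $\mathbb C(z_1)$ is not a square.*

*Proof.* The dual cubic has a flex at a smooth point. So $\gamma$ has an ordinary cusp, possibly at infinity, from which all three tangents coincide. No other branch of $\{\Delta=0\}$ passes through this cusp.

Take a projective chart $(X,Y)$ in which $\gamma=(w^2,\,w^3+O(w^4))$. To leading order, the tangent at $w$ consists of the points
$$\bigl(w^2(1+\lambda),\ w^3(1+\tfrac32\lambda)\bigr),\qquad\text{with}\quad\frac{Y^2}{X^3}\to c(\lambda)=\frac{(1+\frac32\lambda)^2}{(1+\lambda)^3}.$$
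Besides the contact point, this tangent meets $\{\Delta=0\}$ in exactly one point near the cusp, with $\lambda\to-3/4$. The other intersections stay away from the cusp and have $\lambda\to\infty$.

If the line at infinity cuts the tangent at $\lambda_\infty$, the reflection is given by $1/\lambda+1/\lambda'=2/\lambda_\infty$. As $w\to0$, we obtain the following limits.

| Line at infinity | $\lambda_\infty$ | Image $\lambda'$ of $-3/4$ | $c(\lambda')$ | Images of the distant intersections |
|---|---|---|---|---|
| misses the cusp | $\infty$ | $3/4$ | $289/343$ | stay away from the cusp |
| transversal at the cusp | $-1$ | $-3/2$ | $-25/2$ | $c=1/2$ |
| tangent at the cusp | $-2/3$ | $-3/5$ | $5/32$ | $c=27/32$ |

In each case, the image of the nearby intersection traces injectively a branch $(aw^2+\cdots,\,bw^3+\cdots)$ with $ab\ne0$. This branch lies neither on $\gamma$ nor on a line. By the table, no other intersection traces it.

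All three tangents from a point near the cusp have small $w$. So, for $z_1$ generic on the branch, exactly one conjugate of $\Delta(z_0)$ vanishes, and it vanishes simply. The norm therefore has a simple zero along this branch. ∎
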